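\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{The homotopy type of spaces of constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\su}{\mathfrak{su}_2}
\newcommand{\SU}{\mathrm{SU}_2}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cmc}{\textsc{cmc}}
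\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
By solving the loop group monodromy problem in families, we show that the complete conformal immersions of any open Riemann surface into $\bbR^3$ with a given non-zero constant mean curvature have the weak homotopy type of all immersions, with analogues in the other space forms and in compact symmetric spaces.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine the weak homotopy type of the space of conformal constant mean curvature (\cmc) immersions of an open Riemann surface. Let $\Sigma$ be any connected open Riemann surface, of finite or infinite topology. Let $N$ be a complete oriented 3-manifold of constant curvature $c$, and suppose that $H^2+c>0$. We prove in Theorem~\ref{thm:equivalence} that both inclusions
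\[
\left\{\begin{array}{c}\text{complete conformal}\\ \text{immersions $\Sigma\to N$ of}\\ \text{mean curvature $H$}\end{array}\right\}
\subset
\left\{\begin{array}{c}\text{conformal}\\ \text{immersions $\Sigma\to N$ of}\\ \text{mean curvature $H$}\end{array}\right\}
\subset
\left\{\begin{array}{c}\text{all smooth}\\ \text{immersions}\\ \Sigma\to N\end{array}\right\}
\]
are weak homotopy equivalences. In particular, two complete conformal immersions of $\Sigma$ into $\bbR^3$ with $H=1$ can be joined by a path of such immersions exactly when they are regularly homotopic. The same theorem holds for minimal surfaces in compact simply connected symmetric spaces, and we also show that the harmonic maps from $\Sigma$ into such a space have the weak homotopy type of all maps.

For minimal surfaces in $\bbR^n$ there is a developed theory of this kind. Building on work of Alarc\'on and Forstneri\v{c}~\cite{AF14}, Forstneri\v{c} and L\'arusson~\cite{FL} found the weak homotopy type of the space of non-flat conformal minimal immersions, and Alarc\'on and L\'arusson~\cite{AL} showed that the complete ones have the same type. Complete surfaces with $H=1$ in $\bbH^3$ are known to exist in every open conformal type~\cite{ACH}. In these cases $H^2+c=0$, and the Weierstrass data take values in a finite dimensional space. For $H^2+c<0$ our statement is false: the Gauss curvature is at most $H^2+c$, so by the Ahlfors--Schwarz lemma there is no such immersion of $\bbC$.

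The remaining range $H^2+c>0$ includes soap bubbles in $\bbR^3$ and minimal surfaces in $\bbS^3$. Here the literature deals with special classes. The Alexandrov embedded surfaces of finite topology in $\bbR^3$, with varying conformal type, form finite dimensional moduli spaces~\cite{KMP}, which can have large fundamental groups~\cite{MPP}. Further families have been obtained from the representation of Dorfmeister, Pedit and Wu~\cite{DPW}, using symmetric potentials~\cite{KMS,KKRS} or potentials near an explicit limit~\cite{Traizet}. To our knowledge, even the path components of the space of conformal \cmc\ immersions had not been determined for any $\Sigma$ which is not simply connected.

There are two difficulties. The first is that each cycle on $\Sigma$ imposes infinitely many conditions, since its monodromy is a loop which has to be unitarized and closed. We regard the frame and the unitarizer together as a point of a space on which the loop group acts, so that all conditions amount to the monodromy fixing this point. Along an arc the point can be steered almost freely. This lets us follow the scheme of~\cite{AF14,FL}, which combines convex integration on arcs, Mergelyan approximation and a correction of periods. As in Traizet's work~\cite{Traizet}, the correction comes from the implicit function theorem in a Wiener algebra.

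The second difficulty is that the metric cannot be read off from the potential. To obtain completeness we add to the potential a term which is concentrated near the boundary of a domain, modelled on the Riemann--Hilbert deformations of null curves in~\cite{AF15}. It is chosen so that the Iwasawa factorization stays under control, and it increases the distance to the boundary by a universal amount. We make no claim about properness or embeddedness.

\section{The loop group representation}

We treat three classes of maps $f:\Sigma\to N$ together, and call their members \emph{admissible}:
\begin{enumerate}
\item[(i)] conformal immersions of constant mean curvature $H$ into a complete connected oriented 3-manifold of constant curvature $c>-H^2$;
\item[(ii)] conformal minimal immersions into a compact simply connected symmetric space of dimension at least $3$;
\item[(iii)] harmonic maps into a compact simply connected symmetric space.
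\end{enumerate}
In case (i) we scale the metric so that $H^2+c=1$, and in the other cases we put $H=0$. Spaces of smooth maps carry the topology of smooth convergence on compact sets. Fix a holomorphic 1-form $\theta$ on $\Sigma$ without zeros. We use the representation of~\cite{DPW} in the following form.

1. In cases (ii) and (iii) write $N=E/K$, where $E$ is compact and simply connected and $K$ is the fixed group of an involution $\sigma$. Let $\frk\oplus\frp$ be the Cartan decomposition, and put $\calE=E$.

In case (i) identify $\su$ with $(\bbR^3,\times)$, and let $E$ be the simply connected group with Lie algebra $\frk\oplus\frp=\su\oplus s\,\su$, where $s$ is a symbol with $s^2=c$. We identify $\frp$ with $\su$ and put $K=\SU$. Then $E/K$ is the universal cover of $N$. As $N$ is parallelizable it has a spin frame bundle $\calE$, and $E$ acts on $\calE$ from the right, transitively and with discrete stabilizers.

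In all cases $K$ is connected and $\calE\to N$ is a principal $K$-bundle. For a lift $e$ of $f$ to $\calE$, split $e^{-1}\dd e=\omega+\tau$ according to $\frk\oplus\frp$. The differential equation for admissible maps is
\begin{equation}\label{eq:H}
\dd_\omega{*\tau}=H[\tau\wedge\tau],
\end{equation}
where in case (i) the bracket is that of $\su$.

2. Fix $R>1$, with $R>|iH\pm\sqrt c|$ in case (i). The matrix entries of our loops lie in the Banach algebra of series $\sum u_n\lambda^n$ with $\sum|u_n|R^{|n|}<\infty$. In case (i) let $\calG$ be the group of loops in $\mathrm{SL}_2\bbC$, and $\calU$ the subgroup of those which map $\bbS^1$ to $\SU$. In the other cases let $\calG$ be the group of loops in $E^\bbC$ with $\Phi(-\lambda)=\sigma\Phi(\lambda)$, and $\calU$ the subgroup of those which map $\bbS^1$ to $E$.

Let $\calG^+\subset\calG$ consist of the loops which extend holomorphically over the unit disk, and let $\frg^+$ be its Lie algebra. The group $\calG^+$ is connected, as it retracts onto $K^\bbC$. Let $\calB\subset\calG^+$ be the subgroup for which $B(0)$ lies in the solvable factor of a fixed Iwasawa decomposition of $K^\bbC$. Then $\calG^+=K\calB$, and multiplication
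\[
\calU\times\calB\to\calG,\qquad (F,B)\mapsto\Phi=FB
\]
is a diffeomorphism. This is proved in~\cite{DPW} for loops of Sobolev class on $\bbS^1$. The factors stay in our class because $F=\Phi B^{-1}$ is as regular as $\Phi$ on $1/R\le|\lambda|<1$ and extends by reflection. They depend smoothly on $\Phi$ by the inverse function theorem.

3. Define a homomorphism $\ev:\calU\to E$ by substituting $\lambda=1$ in cases (ii) and (iii), and $\lambda^{\pm1}=s\pm iH$ in case (i). The latter means evaluation at the points $iH\pm\sqrt c$ if $c\ne0$, and taking the 1-jet at $iH$ if $c=0$. These are the Sym--Bobenko formulas~\cite{Bobenko}. The map $\ev$ is the identity on $K$. For $a\in\frp^\bbC$ and $k\in\frk$ it sends $\lambda^{-1}a+k+\lambda\bar a$ to the vector with components
\begin{equation}\label{eq:ev}
\omega=k-iH(a-\bar a),\qquad \tau=a+\bar a .
\end{equation}
Hence a lift $e$ determines a unique form
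\begin{equation}\label{eq:alpha}
\alpha=\lambda^{-1}a\theta+k+\lambda\overline{a\theta}
\end{equation}
with $\ev\alpha=e^{-1}\dd e$, where $k$ is now a 1-form. On $\bbS^1$ we have $\alpha=\omega+(\re\lambda)\tau+(\im\lambda-H){*\tau}$, and the Maurer--Cartan equation for $e$ gives
\[
\dd\alpha+\tfrac12[\alpha\wedge\alpha]=(\im\lambda-H)\bigl(\dd_\omega{*\tau}-H[\tau\wedge\tau]\bigr).
\]
Let $(\cdot,\cdot)$ be the complex bilinear extension of the metric on $\frp$. Put
\[
A=\{a\in\frp^\bbC\setminus\{0\}\mid (a,a)=0\}
\]
in cases (i) and (ii), and $A=\frp^\bbC$ in case (iii). By~\eqref{eq:H}, the map $f$ is admissible if and only if $\alpha$ is flat and $a$ takes values in $A$. Then $\partial f/\theta=[e,a]$ is a map into the bundle
\[
Z=\calE\times_KA\subset TN\otimes\bbC .
\]

4. A \emph{potential} is a holomorphic map $\xi$ from $\Sigma$ to the cone
\[
\calC=\lambda^{-1}A+\frg^+ .
\]
This cone is invariant under $\bbC^\times$ and under $\Ad\calG^+$. We write $\xi_{-1}$ for the coefficient of $\lambda^{-1}$. The group $\calG$ acts smoothly from the right on $X=\calE\times\calB$ by
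\begin{equation}\label{eq:action}
(e,B)\cdot\Phi=(e\ev(\hat F),\hat B),\qquad\text{where } B\Phi=\hat F\hat B,\quad \hat F\in\calU,\ \hat B\in\calB .
\end{equation}
A \emph{solution} is a pair $(x,\xi)$ of a potential and a map $x$ into $X$ with
\begin{equation}\label{eq:ode}
\dd x=x\cdot\xi\theta .
\end{equation}
Locally $x=x(z_0)\cdot\Phi$, where $\dd\Phi=\Phi\xi\theta$ and $\Phi(z_0)=1$. So $x$ is single valued exactly when every monodromy $M$ of $\Phi$ fixes $x(z_0)=(e,B)$. By~\eqref{eq:action} this says that $BMB^{-1}$ is unitary and satisfies the closing condition $e\ev(BMB^{-1})=e$. Define
\[
j:X\times\calC\to Z,\qquad j(e,B,\xi)=[e,\Ad_{B(0)}\xi_{-1}].
\]

\begin{lemma}\label{lem:dpw}
If $(x,\xi)$ is a solution with $x=(e,B)$, then the projection $f$ of $e$ is admissible, and $\partial f/\theta=j(x,\xi)$. In cases {\rm(i)} and {\rm(ii)} the induced metric is
\begin{equation}\label{eq:metric}
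|\dd f|=\sqrt2\,|\Ad_{B(0)}\xi_{-1}|\,|\theta| .
\end{equation}
\end{lemma}

\begin{proof}
Locally $B(z_0)\Phi=FB$ and $e=e(z_0)\ev F$. The flat form
\[
F^{-1}\dd F=\Ad_B\xi\,\theta-\dd B\,B^{-1}
\]
takes values in the Lie algebra of $\calU$, and its lowest term is $\lambda^{-1}a\theta$ with $a=\Ad_{B(0)}\xi_{-1}\in A$. So it has the shape~\eqref{eq:alpha}, and it is the form $\alpha$ of $e$. For a null vector $a$ we have $|a+\bar a|^2=2|a|^2$, which gives~\eqref{eq:metric}.
\end{proof}

\section{Families of potentials}

From now on $P$ is a closed Euclidean ball of any dimension and $Q$ is its boundary, which is empty if $P$ is a point. Our starting point is a continuous map
\begin{equation}\label{eq:zeta}
\zeta:P\times\Sigma\to Z\quad\text{with}\quad \zeta_q=\partial f_q/\theta\ \text{ for } q\in Q,
\end{equation}
where $f_q$ is a continuous family of admissible maps. Proposition~\ref{prop:lift} replaces $\zeta$ by a family of potentials, without regard to their monodromy.

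A \emph{formal solution} is a continuous map $(x,\xi):P\times\Sigma\to X\times\calC$ such that every $\xi_p$ is a potential, and $(x_p,\xi_p)$ is a solution for $p$ near $Q$. It is \emph{closed} on a compact set $D\subset\Sigma$ if~\eqref{eq:ode} holds on a neighborhood of $D$ for all $p\in P$. A \emph{deformation} is a homotopy of continuous maps which is stationary for $p$ near $Q$. We measure its size by the diameters of its tracks in a fixed complete metric on $X\times\calC$.

Let $L=\SO(\frp^\bbC)$ in cases (i) and (ii), and let $L$ be the group of translations of $\frp^\bbC$ in case (iii). Then $L$ acts transitively on $A$. Letting $\frg^+$ act on itself by translations, we obtain a transitive holomorphic action of $L\times\frg^+$ on $\calC$. We denote the Lie algebra of this group by $\frl$.

Two forms of the Oka principle are needed. By Bungart's theorem~\cite{Bungart}, a holomorphic principal bundle over a Stein manifold, whose structure group is a complex Banach Lie group, is holomorphically trivial if it is topologically trivial. Further, since $A$ is a complex homogeneous manifold, a continuous map $P\times\Sigma\to A$ which is holomorphic for $p\in Q$ is homotopic relative to $Q\times\Sigma$ to one which is holomorphic for all $p$~\cite[Theorem~5.4.4]{Forstneric}.

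\begin{proposition}\label{prop:lift}
For every $\zeta$ as in~\eqref{eq:zeta} there is a formal solution $(x,\xi)$ such that $j(x,\xi)$ is homotopic to $\zeta$ relative to $Q\times\Sigma$.
\end{proposition}

\begin{proof}
Since $K$ is connected and $P\times\Sigma$ has the homotopy type of a graph, we can write $\zeta=[e,a]$ with continuous maps $e$ and $a$. After a small change of this lift, the frames $e_q$ for $q\in Q$ form a continuous family of smooth maps. Let $\alpha_q$ be their flat forms~\eqref{eq:alpha}. The $(0,1)$-part $\alpha_q''$ takes values in $\frg^+$. Extend it over $P$ by $\alpha''_{tq}=t\alpha_q''$ for $t\in[0,1]$, or by zero if $P$ is a point.

Consider the equation
\begin{equation}\label{eq:dbar}
\bar\partial G\,G^{-1}=-\alpha''
\end{equation}
for a map $G$ from $\Sigma$ to the connected complex Banach Lie group $C(P,\calG^+)$. It is solvable on small disks by rescaling and the implicit function theorem, because the Cauchy transform is a bounded right inverse of $\bar\partial$ on H\"older spaces. Local solutions differ by holomorphic right factors, which define a principal bundle over $\Sigma$. This bundle is topologically trivial, so Bungart's theorem provides a global solution $G$ of~\eqref{eq:dbar}.

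Write $G=\kappa B$ with $\kappa\in K$ and $B\in\calB$, and put
\[
x=(e\kappa,B),\qquad \xi_{-1}=\Ad_{G(0)}^{-1}a .
\]
For $q\in Q$ solve $F^{-1}\dd F=\alpha_q$ locally, so that $e_q=e_0\ev F$ with $e_0$ constant. By~\eqref{eq:dbar} the map $\Phi=FG_q$ is holomorphic. Hence $\xi_q\theta=\Phi^{-1}\dd\Phi$ defines a global potential, with the leading coefficient just given. Moreover $x_q=(e_0,1)\cdot\Phi$, so $(x_q,\xi_q)$ is a solution. Extend the $\frg^+$-part of $\xi_q$ over $P$ in the same way as $\alpha''$. Then $j(x,\xi)=\zeta$ on $P\times\Sigma$.

Now make $\xi_{-1}$ holomorphic for all $p$ by a homotopy relative to $Q\times\Sigma$. Finally, compose with a radial self-map of $P$ which retracts a collar onto $Q$.
\end{proof}

\section{Solutions along arcs}

Equation~\eqref{eq:ode} makes sense along a piecewise smooth arc or graph in $\Sigma$ for merely continuous $\xi$. Lemma~\ref{lem:bundle} shows that it hardly restricts the velocity of $x$. As a result, Lemma~\ref{lem:arc} solves the monodromy problem along an arc for all parameters at once.

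\begin{lemma}\label{lem:bundle}
The map $X\times\calC\to TX$, $(x,\xi)\mapsto x\cdot\xi$, is a smooth fiber bundle with finite dimensional fibers over an open subset of $TX$. In case {\rm(iii)} this subset is $TX$. In the other cases it consists of the vectors $(\dot e,\dot B)$ for which the $\frp$-component of $e^{-1}\dot e$ is non-zero.
\end{lemma}

\begin{proof}
Let $x=(e,B)$. There is a unique decomposition
\[
\Ad_B\xi=(\lambda^{-1}a+k+\lambda\bar a)+\beta
\]
with $a\in A$, $k\in\frk$ and $\beta$ in the Lie algebra of $\calB$. Since $B\exp(t\xi)=\exp(t\Ad_B\xi)B$, we obtain
\[
x\cdot\xi=(e(\omega+\tau),\,\beta B),
\]
with $\omega$ and $\tau$ given by~\eqref{eq:ev}. We may use $(a,\omega,\beta)$ as coordinates on $\{x\}\times\calC$, and the map becomes $(a,\omega,\beta)\mapsto(a+\bar a,\omega,\beta)$. In case (iii) the map $a\mapsto a+\bar a$ is a linear surjection onto $\frp$. In the other cases $\re a$ and $\im a$ are arbitrary orthogonal vectors of equal non-zero length, so it is a sphere bundle $A\to\frp\setminus\{0\}$.
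\end{proof}

We use the one-dimensional case of Gromov's convex integration theorem~\cite{Gromov,EM}. Consider paths in a manifold whose velocities avoid a given subbundle of codimension at least $2$ in the tangent bundle. This relation is open and ample, so it satisfies the relative parametric h-principle. That is, a compact family of paths equipped with vector fields avoiding the subbundle is homotopic, through such families, to one in which the vector fields are the velocities. The homotopy can be kept stationary near a closed set if this already holds near that set.

\begin{lemma}\label{lem:arc}
Let $\gamma\subset\Sigma$ be a smooth compact arc. Suppose that the continuous map $(x,\xi):P\times\gamma\to X\times\calC$ satisfies~\eqref{eq:ode} near $(Q\times\gamma)\cup(P\times\partial\gamma)$. Then there is a homotopy, stationary near this set, to a map which satisfies~\eqref{eq:ode} on all of $P\times\gamma$.
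\end{lemma}

\begin{proof}
Parametrize $\gamma$ and absorb the factor $\theta(\dot\gamma)\in\bbC^\times$ into $\xi$. We have to make the vector field $x\cdot\xi$ equal to the velocity of $x=(e,B)$.

The component along $\calB$ is subject to no constraint. Here it suffices to smooth $B$ chart by chart, away from the given set, and then to move the vector field linearly to the velocity. The same applies to $e$ in case (iii). In the other cases the constraint on $e$ is to avoid a subbundle of codimension $\dim\frp\ge3$, and we apply Gromov's theorem.

This gives a homotopy of $x\cdot\xi$ within the open set of Lemma~\ref{lem:bundle}. By that lemma it lifts to a homotopy of $(x,\xi)$ which is stationary near the given set.
\end{proof}

\section{Closing the monodromy}

Call a compact set $S\subset\Sigma$ \emph{Runge} if no component of its complement is relatively compact. For a finite subcomplex this means that $H_1(S)\to H_1(\Sigma)$ is injective. By the Bishop--Mergelyan theorem~\cite{Bishop}, a continuous function on a Runge set which is holomorphic in the interior is a uniform limit of holomorphic functions on $\Sigma$.

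Approximating $\xi$ disturbs the monodromy. Proposition~\ref{prop:closing} repairs it, and needs no nondegeneracy hypothesis. Proposition~\ref{prop:handle} then extends a solution over a handle.

\begin{proposition}\label{prop:closing}
Let $Y\subset\Sigma$ be a finite connected piecewise smooth Runge graph containing $z_0$, and let $(x,\xi):P\times Y\to X\times\calC$ be continuous and satisfy~\eqref{eq:ode}. There are holomorphic functions $\phi_1,\dots,\phi_m$ on $\Sigma$ and a constant $C$ with the following property. For every continuous $\xi':P\times Y\to\calC$ sufficiently close to $\xi$ there is a continuous map $v:P\to\frl^m$ with
\begin{equation}\label{eq:v}
\|v(p)\|\le C\sup_Y\|\xi_p'-\xi_p\|,
\end{equation}
such that all monodromies along $Y$ of $\exp\bigl(\sum\phi_iv_i(p)\bigr)\cdot\xi_p'$ fix $x_p(z_0)$.
\end{proposition}

\begin{proof}
Choose a maximal tree in $Y$, and an interior point $z_i$ on each of the remaining $m$ edges. Then $\pi_1(Y,z_0)$ is generated by loops $\gamma_i$ which run once through the $i$-th of these edges and otherwise stay in the tree. For continuous functions $\phi_i$ on $Y$, let $M_i$ be the monodromy of $\exp(\sum\phi_lv_l)\cdot\xi'_p$ along $\gamma_i$, and consider
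\[
\Theta_p(v,\xi'_p)=\bigl(x_p(z_0)\cdot M_1,\dots,x_p(z_0)\cdot M_m\bigr)\in X^m .
\]
This map is smooth in $(v,\xi'_p)$, with derivatives continuous in $p$. Each component of $\Theta_p(0,\xi_p)$ equals $x_p(z_0)$. At $(0,\xi_p)$ the variation of $M_i$ in the direction $v$ is
\begin{equation}\label{eq:variation}
\dot M_i=\Bigl(\sum_l\int_{\gamma_i}\Ad_\Phi(v_l\cdot\xi_p)\,\phi_l\theta\Bigr)M_i ,
\end{equation}
where $v_l\cdot\xi_p$ denotes the infinitesimal action of $\frl$ on $\calC$.

Replace for a moment $\phi_l\theta$ in~\eqref{eq:variation} by the unit mass at $z_l$. The $i$-th component of the resulting linear map is
\begin{equation}\label{eq:dirac}
v_i\mapsto x_p(z_i)\cdot\bigl(v_i\cdot\xi_p(z_i)\bigr)\in T_{x_p(z_i)}X,
\end{equation}
followed by the differential of the action of $\Phi(z_i)^{-1}M_i$. By transitivity, $\frl$ maps onto the tangent space of $\calC$, and by Lemma~\ref{lem:bundle} this maps onto the tangent space of $X$. Both maps have finite dimensional kernel. So~\eqref{eq:dirac} has a bounded right inverse, which a partition of unity makes continuous in $p$.

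Now take $\phi_l$ supported in a short subarc about $z_l$, with $\phi_l\theta$ non-negative and of integral $1$. Then approximate $\phi_l$ on $Y$ by a holomorphic function on $\Sigma$. In this way $\partial_v\Theta_p(0,\xi_p)$ becomes as close as we like to the linear map above, in operator norm and uniformly in $p$. Hence it too has a right inverse $T_p$ which is continuous in $p$.

The equation $\Theta_p(T_pw,\xi_p')=\Theta_p(0,\xi_p)$ is now solved for small $w$ by the implicit function theorem. The constants are uniform because $P$ is compact, and $v=T_pw$ is continuous and satisfies~\eqref{eq:v}.
\end{proof}

The following remark will be used to turn solutions on a domain into formal solutions. Let $S$ be a subcomplex and a deformation retract of a smoothly bounded compact domain $D$. Suppose that $x'$ is defined near $P\times D$ and agrees with $x$ for $p$ near $Q$. Then
\begin{equation}\label{eq:extension}
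\parbox{0.8\textwidth}{every deformation from $x$ to $x'$ over $S$ extends to a deformation of $x$ over $\Sigma$, whose final map equals $x'$ near $D$.}
\end{equation}
Indeed, enlarge $D$ slightly, and let $Q'$ be a thin closed collar of $Q$. Then $(P\times S)\cup(Q'\times D)$ is a deformation retract of $P\times D$, so the deformation extends over $D$ with the prescribed ends. It extends over $\Sigma$ by the homotopy extension property. Note also that two sufficiently close maps into $X$ are joined by a short homotopy which is stationary where they agree, obtained from the exponential maps of $E$ and $\calB$.

\begin{proposition}\label{prop:handle}
Let $D\subset\operatorname{int}D'$ be connected, smoothly bounded Runge domains. Assume that $D'$ deformation retracts onto $S$, where $S=D$ or $S=D\cup\gamma$ for a smooth arc $\gamma$ attached transversally to $D$ at its two ends. Then a formal solution which is closed on $D$ can be deformed into one which is closed on $D'$, by a deformation which is arbitrarily small on $P\times D$.
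\end{proposition}

\begin{proof}
If $S=D$, the solution continues to a neighborhood of $D'$ with the same potentials, and we apply~\eqref{eq:extension}.

Let $S=D\cup\gamma$. Lemma~\ref{lem:arc} gives a deformation $(x^t,\xi^t)$ over $S$, stationary on $D$, such that $(x^1,\xi^1)$ satisfies~\eqref{eq:ode} on $S$. Two nearby points of $A$ differ by the exponential of a unique small element of the Lie algebra of $L$ orthogonal to the stabilizer of the first. So by subdividing the $t$-interval we can write
\[
\xi^1=\exp(u_n)\cdots\exp(u_1)\cdot\xi
\]
with continuous maps $u_i:P\times S\to\frl$ which vanish on $D$ and for $p$ near $Q$.

A partition of unity on $\gamma$ approximates $u_i$ by a finite sum of products $\psi(z)w(p)$. Here $\psi$ is a continuous scalar function on $S$ which vanishes on $D$, and $w:P\to\frl$ vanishes near $Q$. Approximating each $\psi$ by a holomorphic function on $\Sigma$, we obtain a family of potentials $\xi'$. It equals $\xi$ near $Q$ and is as close to $\xi^1$ on $P\times S$ as we wish.

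Choose a graph $Y\subset S$ which is a deformation retract of $S$ and contains a point $z_0\in D$. Apply Proposition~\ref{prop:closing} to $(x^1,\xi^1)$, and take the approximation above fine enough. The corrected potentials $\xi''$ are still arbitrarily close to $\xi^1$ on $P\times S$, and by~\eqref{eq:v} they equal $\xi$ near $Q$. Their monodromies on $D'$ fix $x_p(z_0)$. Hence there is a solution $(x'',\xi'')$ near $D'$ with $x''_p(z_0)=x_p(z_0)$, and $x''$ is close to $x^1$ on $P\times S$.

Scaling all the exponents to zero deforms $\xi''$ to $\xi$ over $\Sigma$, and these exponents are small on $D$. Over $S$ we deform $x$ to $x^1$ and then to $x''$, and we extend by~\eqref{eq:extension}.
\end{proof}

\section{Construction of the homotopy}

Exhaust $\Sigma$ by connected, smoothly bounded Runge domains $D_0\subset D_1\subset\cdots$, starting with a disk about a point $z_0$. By attaching one handle at a time, we arrange that consecutive domains are as in Proposition~\ref{prop:handle}.

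We may take the boundaries real analytic. By a theorem of Ahlfors~\cite{Ahlfors}, each $D_n$ then carries a non-constant holomorphic function of modulus $1$ on the boundary. It extends by reflection and has no critical points on the boundary. Approximating it by a function on $\Sigma$ and moving $D_n$ slightly, we achieve that each $D=D_n$ satisfies:
\begin{equation}\label{eq:level}
\parbox{0.8\textwidth}{$D$ is a component of $\{|g|\le1\}$ for a holomorphic function $g$ on $\Sigma$ with $\dd g\ne0$ on $\partial D$.}
\end{equation}
Proposition~\ref{prop:lift} provides potentials in the right homotopy class, and Proposition~\ref{prop:handle} closes them on one domain after another. Between these steps we increase the distance from $z_0$ to the boundary.

\begin{theorem}\label{thm:main}
Every map $\zeta$ as in~\eqref{eq:zeta} is homotopic relative to $Q\times\Sigma$ to $\partial f_p/\theta$, where $f_p$, $p\in P$, is a continuous family of admissible maps extending the given family over $Q$. In cases {\rm(i)} and {\rm(ii)} the family can be chosen so that $f_p$ is complete for every $p\in P\setminus Q$.
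\end{theorem}

\begin{proof}
Begin with the formal solution of Proposition~\ref{prop:lift}. Integrating~\eqref{eq:ode} from $x_p(z_0)$ and applying~\eqref{eq:extension} with $S=\{z_0\}$, we make it closed on $D_0$. Let $P_1\subset P_2\subset\cdots$ be compact sets which exhaust $P\setminus Q$.

Suppose that the formal solution is closed on $D_{n-1}$. Proposition~\ref{prop:handle} deforms it into one which is closed on $D_n$. In cases (i) and (ii) a further deformation, again arbitrarily small on $P\times D_{n-1}$, keeps it closed on $D_n$ and achieves
\begin{equation}\label{eq:distance}
\operatorname{dist}_p(z_0,\partial D_n)>n\qquad\text{for all } p\in P_n
\end{equation}
in the metric~\eqref{eq:metric}. It consists of finitely many applications of Proposition~\ref{prop:stretch}, which we postpone to the last section.

We choose the whole $n$-th deformation to have size less than $2^{-n}$ on $P\times D_{n-1}$. In cases (i) and (ii) we also make it so small there that it changes the metric~\eqref{eq:metric} by a factor of at least $\exp(-2^{-n})$.

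The infinite concatenation of these deformations converges locally uniformly. It is a homotopy relative to $Q\times\Sigma$, and its final map $(x,\xi)$ is a continuous family of solutions on $\Sigma$. Lemma~\ref{lem:dpw} gives admissible maps $f_p$ with $\partial f_p/\theta=j(x_p,\xi_p)$. By the Cauchy estimates and the smoothness of~\eqref{eq:action}, they depend continuously on $p$ together with all their derivatives. Applying $j$ to the homotopy proves the first claim.

By~\eqref{eq:distance}, the distance from $z_0$ to $\partial D_n$ in the metric of $f_p$ is at least $n/3$ for $p\in P_n$. So for $p\notin Q$ every divergent path has infinite length.
\end{proof}

\begin{theorem}\label{thm:equivalence}
In cases {\rm(i)} and {\rm(ii)}, the inclusions
\[
\{\text{complete admissible maps}\}\subset\{\text{admissible maps}\}\subset\{\text{smooth immersions }\Sigma\to N\}
\]
are weak homotopy equivalences. In case {\rm(iii)}, the inclusion of the harmonic maps into the continuous maps $\Sigma\to N$ is a weak homotopy equivalence.
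\end{theorem}

\begin{proof}
Theorem~\ref{thm:main}, for balls of all dimensions, says that $f\mapsto\partial f/\theta$ is a weak homotopy equivalence from the admissible maps to $C(\Sigma,Z)$. In cases (i) and (ii) it says the same for the complete admissible maps, since a complete family over $Q$ extends to a complete family over $P$. In case (iii) the space $Z$ is a vector bundle over $N$, and the claim follows.

In the other cases let $V$ be the bundle of linearly independent pairs of tangent vectors of $N$. The form $\theta$ trivializes $T\Sigma$. Since $\dim N>2$, the Smale--Hirsch theorem~\cite{Hirsch,EM} states that $f\mapsto\dd f$ is a weak homotopy equivalence from the immersions to $C(\Sigma,V)$. The map $a\mapsto(2\re a,-2\im a)$ identifies $Z$ with the orthogonal pairs of equal length, which form a deformation retract of $V$, and it takes $\partial f/\theta$ to $\dd f$. So all three spaces map to $C(\Sigma,V)$ by weak homotopy equivalences which are compatible with the inclusions.
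\end{proof}

As an example, let $\Sigma$ have finite first Betti number $b$, so that it is homotopy equivalent to a bouquet of $b$ circles. The complete conformal immersions of $\Sigma$ with a given mean curvature $H\ne0$ in $\bbR^3$, or $|H|>1$ in $\bbH^3$, have the weak homotopy type of
\[
\SO_3\times(\Omega\,\SO_3)^b .
\]
There are exactly $2^b$ path components, and each has $\pi_1=\mathbb{Z}_2$ and $\pi_2=\mathbb{Z}^b$. For any $H$ in $\bbS^3$, the weak homotopy type is obtained by replacing $\SO_3$ with $\SO_4$. In particular, every complete conformal immersion $\bbC^\times\to\bbR^3$ with $H=1$, whatever its umbilics and its ends, can be deformed through such immersions into either the round cylinder or its double cover, and not into both.

\section{Completeness}

We finish by establishing~\eqref{eq:distance}, and so assume that we are in case (i) or (ii). The point of the next proposition is that the gain $\delta$ does not depend on the solution, so that the construction can be repeated.

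\begin{proposition}\label{prop:stretch}
There is a constant $\delta>0$, depending only on the loop group and the metric on $\frp$, with the following property. Let $D$ be a connected Runge domain with~\eqref{eq:level} and $z_0\in\operatorname{int}D$, and let $D'\subset\operatorname{int}D$ and $P'\subset P\setminus Q$ be compact. Then a formal solution which is closed on $D$ can be deformed into another one, closed on $D$, such that $\operatorname{dist}_p(z_0,\partial D)$ increases by at least $\delta$ for all $p\in P'$. The deformation can be made arbitrarily small on $P\times D'$.
\end{proposition}

\begin{proof}
Choose $C_0$ larger than the norms of all loops $\lambda^{-1}b_0$ with $b_0\in\frp^\bbC$ and $|b_0|=1$. Then choose $\epsilon>0$ so that, for every $\eta$ in the Lie algebra of $\calG$ with $\|\eta\|\le\epsilon C_0$, the factor $B_1\in\calB$ of $\exp\eta=F_1B_1$ satisfies
\begin{equation}\label{eq:epsilon}
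|\Ad_{B_1(0)}a|\ge\tfrac12|a|\qquad\text{for all } a\in\frp^\bbC .
\end{equation}
We will show that $\delta=\epsilon/11$ works. Let $x=(e,B)$, and abbreviate $h=\xi_{-1}$.

We first choose the direction of the perturbation. For $w,u\in\frp^\bbC$ put
\[
n=(h,w)w-\tfrac12(w,w)h,\qquad v=(n,h)u-(n,u)h,\qquad y=(n,\cdot)v-(v,\cdot)n .
\]
Since $h$ is null, $(n,n)=(n,v)=0$. Hence $y$ lies in the Lie algebra of $L$, depends polynomially on $(h,w,u)$, and satisfies
\[
y^2=-(v,v)(n,\cdot)n,\qquad y^3=0 .
\]
For $\beta\in\frg^+$ define near $\partial D$ the loop
\begin{equation}\label{eq:b}
b=\bigl(\tfrac12\lambda^{-1}y^2h+\beta\bigr)\frac{g\,\theta}{\dd g} .
\end{equation}

Over $P\times\partial D$ the real orthogonal complement of $\re h$ and $\im h$ is an orientable vector bundle of positive rank, so it has a unit section $u_0$. Take $w=\bar h$ and $u=tu_0$ with $t>0$. Then $y^2h$ is $t^2$ times a non-zero vector. Choose the function $t$ so that the coefficient $b_0$ of $\lambda^{-1}$ in $\Ad_Bb$ has length $1$. This coefficient does not depend on $\beta$, and we choose $\beta$ so that $b=\Ad_B^{-1}(\lambda^{-1}b_0)$.

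The function $g$ has a zero in $D$, so $\partial D$ is a Runge set in $\Sigma^*=\Sigma\setminus g^{-1}(0)$. Every holomorphic function on $\Sigma^*$ is a locally uniform limit of functions $\psi/g^m$ with $\psi$ holomorphic on $\Sigma$. To see this, extend it from the graph of $1/g$ to the Stein manifold $\Sigma\times\bbC$ and truncate the power series in the second variable.

Using a partition of unity as in Proposition~\ref{prop:handle}, we can therefore approximate $w$, $u$ and $\beta$ on $P\times\partial D$ by continuous families which become holomorphic on $\Sigma$ after multiplication by a fixed power of $g$. We keep the same letters for these, and define $y$ and $b$ from them by the formulas above. On a closed collar $W$ of $\partial D$ in $D$, of the form $\rho\le|g|\le1$ and free of critical points of $g$, we then have for all $p$
\begin{equation}\label{eq:bounds}
\|\Ad_Bb\|\le C_0,\qquad |(\Ad_Bb)_{-1}|\ge\tfrac12 .
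\end{equation}

Now let $\chi:P\to[0,1]$ be continuous, equal to $0$ near $Q$ and to $1$ on $P'$. For a large integer $\nu$ put $\phi=\chi\sqrt{2\epsilon\nu}\,g^\nu$ and
\[
\xi'=\exp(\phi y,\,\phi^2\beta)\cdot\xi=\xi+\lambda^{-1}\phi\,yh+\phi^2\bigl(\tfrac12\lambda^{-1}y^2h+\beta\bigr).
\]
For large $\nu$ the exponent is holomorphic on $\Sigma$, so $\xi'$ is a family of potentials. Since $|g|<1$ in the interior of $D$, the exponent tends to zero exponentially in $\nu$ on compact subsets of the interior.

Apply Proposition~\ref{prop:closing} to $(x,\xi)$, on a graph through $z_0$ in the interior of $D$ onto which $D$ retracts. This corrects $\xi'$ to a family $\xi^\nu$, and gives solutions $x^\nu=(e^\nu,B^\nu)$ near $D$ with $x^\nu(z_0)=x(z_0)$. On $D$ we have $\xi'=O(\nu)$, so by~\eqref{eq:v} the difference $\xi^\nu-\xi'$ is exponentially small on all of $P\times D$.

On compact subsets of the interior of $D$, the pair $(x^\nu,\xi^\nu)$ converges to $(x,\xi)$ uniformly in $p$, and the two agree near $Q$. Scaling the exponents and using~\eqref{eq:extension}, we obtain a deformation which is small on $P\times D'$.

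It remains to estimate the metric. Let $p\in P'$. By~\eqref{eq:b}, on $W$ we have
\begin{equation}\label{eq:difference}
(\xi^\nu-\xi)\theta=\epsilon\,b\,\dd(g^{2\nu})+O(\sqrt\nu\,|g|^\nu)+o(1).
\end{equation}
Here and below all error terms are uniform. Let $z$ lie in the layer
\[
W_\nu=\{z\in W\mid \tfrac12\le|g(z)|^{2\nu}\le1\}.
\]
Join the inner boundary of $W$ to $z$ by the curve on which $\arg g$ is constant. Along it let $\Phi$ and $\Phi^\nu$ be the solutions for $\xi$ and $\xi^\nu$ with initial value $1$. Then $\Psi=\Phi^\nu\Phi^{-1}$ satisfies
\[
\dd\Psi=\Psi\,\Ad_\Phi(\xi^\nu-\xi)\,\theta .
\]
Along the curve the error terms in~\eqref{eq:difference} have $L^1$-norm $o(1)$. The measure $|\dd(g^{2\nu})|$ has mass at most $1$ and concentrates at $z$. So replacing $\Ad_\Phi b$ by its value at $z$ also causes an error of $L^1$-norm $o(1)$. By Gronwall's inequality, $\Psi=\exp(\epsilon g^{2\nu}\Ad_\Phi b)+o(1)$ at $z$.

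At the initial point of the curve $x^\nu$ converges to $x$. It follows that on $W_\nu$
\[
x^\nu=x\cdot\exp(\epsilon g^{2\nu}b)+o(1).
\]
By~\eqref{eq:action} this gives $B^\nu=B_1B+o(1)$, where $B_1$ is the factor in $\calB$ of $\exp(\epsilon g^{2\nu}\Ad_Bb)$. On $W_\nu$ the form $\dd(g^{2\nu})$ has size comparable to $\nu$, and dominates both $\xi\theta$ and the errors in~\eqref{eq:difference}. Therefore
\[
\Ad_{B^\nu(0)}\xi^\nu_{-1}\,\theta=\epsilon\bigl(\Ad_{B_1(0)}(\Ad_Bb)_{-1}+o(1)\bigr)\dd(g^{2\nu}).
\]
By~\eqref{eq:metric}, \eqref{eq:epsilon} and~\eqref{eq:bounds}, for large $\nu$ the new metric is at least $\frac{\epsilon}{5}|\dd(g^{2\nu})|$ on $W_\nu$. So every path which crosses $W_\nu$ has length at least $\epsilon/10$.

Finally, fix a closed collar of $\partial D$ so thin that for every $p$ its points are within distance $\epsilon/300$ of $\partial D$ in the old metric. Outside this collar the new metrics converge uniformly to the old ones. For large $\nu$ the collar contains $W_\nu$, and a path from $z_0$ to $\partial D$ has new length at least $\operatorname{dist}_p(z_0,\partial D)-\epsilon/110$ before it first reaches the collar, the distance being the old one. Afterwards it still has to cross $W_\nu$. The distance thus increases by at least $\epsilon/10-\epsilon/110=\delta$.
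\end{proof}

\end{document}
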